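\documentclass[12pt]{article}

\usepackage[english]{babel}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\title{Uniquely Hamiltonian Graphs\\ of Large Girth and Large Minimum Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that for all $d \ge 3$ and $g \ge 3$ there is a graph of minimum degree $d$ and girth $g$ which contains exactly one hamiltonian cycle. Thus no constant lower bounds on minimum degree and girth, even when imposed together, force a second hamiltonian cycle. This gives a strong answer to a question of Fleischner, who asked for minimum degree at least~3 and girth at least~4. More generally, for all $k \ge 0$ and $d,g,c \ge 3$ we construct infinitely many graphs with exactly $k$ hamiltonian cycles, minimum degree $d$, girth $g$, and chromatic number $c$. By a theorem of Thomassen on bipartite graphs, the condition $c \ge 3$ cannot be dropped. The proof combines a family of graphs having a unique hamiltonian path between two given vertices with the augmented trees of Alon, Kostochka, Reiniger, West, and Zhu. It does not use a computer.
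\end{abstract}

\section{Introduction}
\label{sect:intro}

The study of \emph{uniquely hamiltonian} graphs, those with exactly one hamiltonian cycle, goes back to Smith, whose parity theorem~\cite{Tu46} implies that no such graph is cubic. Thomason~\cite{Th78} ruled out all graphs in which every degree is odd. Sheehan~\cite{Sh75} conjectured that 4-regular graphs can be ruled out as well, which would exclude $r$-regular graphs for every $r \ge 3$. Thomassen~\cite{Th98} excluded $r \ge 300$, Haxell, Seamone, and Verstraete~\cite{HSV07} excluded $r \ge 23$, and Liu, Liu, and Ning~\cite{LLN26} recently reached $r \ge 17$.

Without regularity, uniquely hamiltonian graphs need not have vertices of degree~2. Entringer and Swart~\cite{ES80} found examples of minimum degree~3, and Fleischner~\cite{Fl14} found examples of minimum degree~4. Brinkmann and De Pauw~\cite{BD24} refined Fleischner's method and realised every finite set of degrees with minimum~4 other than $\{4\}$, $\{4,5\}$, and $\{4,6\}$. Goedgebeur, Meersman, and Zamfirescu~\cite{GMZ20} noted the lack of an example of minimum degree at least~5, and we are not aware of a published one. In the other direction, Bondy and Jackson~\cite{BJ98} showed that a uniquely hamiltonian graph of order $n$ has minimum degree $O(\log n)$; see also Abbasi and Jamshed~\cite{AJ06}. The conjecture of Bondy and Jackson that in the planar case there are always two vertices of degree~2 was recently proved by Li, Yu, and Zhou~\cite{LYZ26}.

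The examples of Entringer and Swart contain triangles, and so do the examples of minimum degree~4 just mentioned. Fleischner~\cite[p.~176]{Fl14} asked whether a uniquely hamiltonian graph can have minimum degree at least~3 and girth at least~4. Seamone~\cite{Se15} showed that it can, and examples of minimum degree~3 and girth~5 were found by computer~\cite{Ro17,GMZ20}. Forbidding all odd cycles has a much stronger effect. Thomassen~\cite{Th96} proved that a bipartite uniquely hamiltonian graph has a vertex of degree~2. He also showed that a bipartite hamiltonian graph of minimum degree $d \ge 4$ and girth $g$ has at least $2^{1-d}d!$ and at least $(3/2)^{g/8}$ hamiltonian cycles. A graph of large girth is bipartite within a large distance of each vertex, so one might expect large girth and large minimum degree together to force at least a second hamiltonian cycle. We show that they do not.

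The paper is organised in the following way. In Section~\ref{sect:construction} we construct graphs with a unique hamiltonian path between two given vertices. The key step is Lemma~\ref{lem:necklace}, which concerns a family of graphs we call necklaces. From necklaces we build frames. These are graphs of large girth in which all vertices have large degree, except for some vertices of degree~2 into which other graphs can be substituted with considerable freedom.

In Section~\ref{subsect:main} we substitute frames into each other along an augmented tree of Alon, Kostochka, Reiniger, West, and Zhu~\cite{AKRWZ16}. This yields our main result, Theorem~\ref{thm:main}: \emph{for all $d,g \ge 3$ there is a $3$-colourable uniquely hamiltonian graph of minimum degree $d$ and girth at least $g$.} In Section~\ref{subsect:k} we deduce that the number of hamiltonian cycles, the minimum degree, the girth, and the chromatic number can be prescribed independently, provided that the last three are at least~3. We conclude in Section~\ref{subsect:remarks} with remarks on the order of our graphs and on the problems which remain open.

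\section{Construction of graphs with a unique hamiltonian path}
\label{sect:construction}

All graphs are finite and simple, and forests have infinite girth. A \emph{route} is a graph with a designated \emph{first} vertex and a designated \emph{last} vertex, its \emph{ends}, which contains exactly one hamiltonian path from the first vertex to the last. The one-vertex graph is a route, its vertex being both first and last. The \emph{full degree} of a vertex in a route is its degree, increased by one if it is the first vertex and by one if it is the last. This is the degree it has once the route is attached to a larger graph by one edge at each end.

We shall often use the following fact.

\begin{observation}\label{obs:cut}
Let $Y$ be an induced subgraph of a graph $G$. Let $P$ be a path in $G$ with both endpoints outside $Y$, or a cycle in $G$ which is not contained in $Y$. If $P$ uses at most three edges with exactly one end in $Y$, then $P \cap Y$ is empty or a path.
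\end{observation}

\begin{proof}
Each component of $P \cap Y$ is a path and accounts for two such edges.
\end{proof}

\subsection{Necklaces}
\label{subsect:necklaces}

Let $r \ge 1$ and $N = 5r$, and consider the cycle
$$Z = a\,x_1 m_1\, x_2 m_2 \ldots x_N m_N\, a,$$
oriented as written. We call $x_1, \ldots, x_N$ \emph{slots} and $m_1, \ldots, m_N$ \emph{beads}, and we put $x_{N+1} = a$. The vertex $x_i$ is \emph{red} if $i \equiv 1,2,3 \pmod 5$ and \emph{blue} otherwise. In particular, $a$ is red. Beads are not coloured. The \emph{type} of $m_i$ is the ordered pair formed by the colours of $x_i$ and $x_{i+1}$, see Table~\ref{table:types}.

\begin{table}[htb]
\centering
\begin{tabular}{lccccc}
\toprule
$i \bmod 5$ & 1 & 2 & 3 & 4 & 0 \\
\midrule
Colour of $x_i$ & red & red & red & blue & blue \\
Type of $m_i$ & RR & RR & RB & BB & BR \\
\bottomrule
\end{tabular}
\caption{Colours and types along the cycle $Z$.}
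\label{table:types}
\end{table}

A \emph{necklace} is a graph obtained from $Z$ by adding two vertices $s$ and $t$, the edges $sa$ and $tm_N$, and an arbitrary set of further edges, called \emph{chords}, each of which joins
\begin{itemize}
\item two beads of the same type, or
\item $s$ and a bead of type RR, or
\item $t$ and a bead of type BB.
\end{itemize}
For a necklace $M$, let $M^+$ be the graph obtained from $M$ by joining $s$ to every red slot and $t$ to every blue slot.

\begin{lemma}\label{lem:necklace}
For every necklace $M$, the only hamiltonian $st$-path of $M^+$ is
$$s\,a\,x_1 m_1 \ldots x_N m_N\,t.$$
\end{lemma}

\begin{proof}
Let $P$ be a hamiltonian $st$-path of $M^+$. Let $y$ and $z$ be the neighbours on $P$ of $s$ and $t$, respectively, and put $Q = P - s - t$. Then $Q$ is a $yz$-path with vertex set $V(Z)$. The vertex $y$ is red or a bead of type RR, while $z$ is blue, a bead of type BB, or $m_N$. In particular, $y$ is not blue and $z$ is not red.

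A coloured vertex has no neighbours in $V(Z)$ apart from its two neighbours on $Z$. Hence $Q$ contains both edges of $Z$ at every coloured vertex other than $y$ and $z$. If $y$ or $z$ is coloured, then $Q$ contains exactly one edge of $Z$ at that vertex. Note also that every edge of $Z$ has a coloured end.

If $y$ were a bead of type RR, then its two neighbours on $Z$ would be red and different from $y$ and $z$, so $y$ would have degree~2 in $Q$. Thus $y$ is red. In the same way, $z$ is not a bead of type BB. Let $e = yy'$ be the edge of $Z$ at $y$ which does not lie in $Q$. Two cases remain.

\smallskip

\noindent \textsc{Case 1.} \emph{$z = m_N$.} Then $Q$ contains every edge of $Z$ except $e$. So $Q = Z - e$ and $y' = m_N$. The only red neighbour of $m_N$ is $a$. Hence $y = a$, and $P$ is the path in the statement.

\smallskip

\noindent \textsc{Case 2.} \emph{$z$ is blue.} Let $f = zz'$ be the edge of $Z$ at $z$ which does not lie in $Q$. No edge of $Z$ joins a red and a blue vertex, so $e \ne f$. The path $Q$ contains $Z - e - f$. As it has $|V(Z)| - 1$ edges, it contains exactly one further edge, and this edge is a chord.

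The degree of a vertex in $Z - e - f$ is 2 minus the number of times it occurs in the list $y,y',z,z'$. Its degree in $Q$ is 2 minus the number of times it occurs in the list $y,z$. Therefore the chord is $y'z'$, and $y'$ and $z'$ are distinct beads of the same type. Since $y'$ has a red neighbour and $z'$ has a blue neighbour, this type is RB or BR.

If the type is RB, then $y$ immediately precedes $y'$ on $Z$ and $z$ immediately follows $z'$. So the segment of $Z$ leading forwards from $y'$ to $z'$ avoids $e$ and $f$. If the type is BR, then $y$ immediately follows $y'$ and $z$ immediately precedes $z'$. So the segment leading forwards from $z'$ to $y'$ avoids $e$ and $f$. In either situation this segment and the chord $y'z'$ form a cycle in $Q$, a contradiction.
\end{proof}

\subsection{Frames}
\label{subsect:frames}

Let $F$ be a graph with a given hamiltonian path. Suppose that some pairwise non-adjacent inner vertices of this path, each of degree~2 in $F$, are designated as \emph{slots}. Suppose further that each slot $x$ is assigned a \emph{hub}, a vertex which is neither a slot nor a neighbour of $x$. Several slots may have the same hub. A \emph{filling} of $F$ is a graph obtained by doing the following for every slot $x$.
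\begin{enumerate}
\item Replace $x$ with a route $Y_x$. Join the predecessor of $x$ on the given path to the first vertex of $Y_x$, and the successor of $x$ to the last vertex of $Y_x$. We call these two edges \emph{link edges}.
\item Join the hub of $x$ to an arbitrary, possibly empty, set of vertices of $Y_x$. We call these edges \emph{hub edges}.
\end{enumerate}
We say that $F$ is a \emph{frame} if every filling of $F$ is a route whose first and last vertices are those of the given path. Since $F$ is a filling of itself, every frame is a route. The one-vertex graph, with no slots, is a frame.

Filling a slot is a form of the splicing operation of Fleischner~\cite{Fl14}. That splicing preserves uniqueness when the hub is an end of the path was observed by Brinkmann and De Pauw~\cite[Corollary~3.2]{BD24}. They apply it to a fixed graph derived from the Petersen graph, whose role is played here by the necklaces.

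Let $F$ be a frame, $u$ a vertex of $F$ which is not a slot, and $M$ a necklace disjoint from $F$. We form the graph $M[F,u]$ from $F \cup (M - a)$ by adding three edges: one from $s$ to the first vertex of $F$, one from the last vertex of $F$ to $x_1$, and the edge $um_N$. Its given hamiltonian path starts at $s$, follows the given path of $F$, and continues with $x_1m_1 \ldots x_Nm_N\,t$. Its slots are those of $F$, which keep their hubs, together with $x_1, \ldots, x_N$. The hub of $x_i$ is $s$ if $x_i$ is red, and $t$ if $x_i$ is blue.

\begin{lemma}\label{lem:extension}
The graph $M[F,u]$ is a frame. If $F$ and $M$ have girth at least $g$, then so does $M[F,u]$.
\end{lemma}

\begin{proof}
Neither $u$ nor an end of $F$ is a slot, so the slots of $M[F,u]$ have degree~2 and are pairwise non-adjacent. No slot is adjacent to its hub.

Let $G$ be a filling of $M[F,u]$. The part of $G$ which arises from $F$ is a filling of $F$, and hence a route. Denote it by $Y_a$. Traversing each of $Y_a, Y_{x_1}, \ldots, Y_{x_N}$ from its first vertex to its last, we obtain a hamiltonian $st$-path of $G$.

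Now let $P$ be any hamiltonian $st$-path of $G$. Exactly three edges of $G$ leave $Y_a$. The edges leaving $Y_{x_i}$ are two link edges and some edges to the hub of $x_i$. This hub is an endpoint of $P$, so $P$ uses at most one of the latter. By Observation~\ref{obs:cut}, the path $P$ meets each of $Y_a, Y_{x_1}, \ldots, Y_{x_N}$ in a single subpath. Contracting these subpaths to the vertices $a, x_1, \ldots, x_N$ turns $P$ into a hamiltonian $st$-path of $M^+$. This must be the path from Lemma~\ref{lem:necklace}. Each edge of that path comes from exactly one edge of $G$, so $P$ enters each of the routes at its first vertex and leaves it at its last. This determines $P$. Hence $G$ is a route.

For the second statement, consider a cycle of $M[F,u]$ which is not contained in $F$. By Observation~\ref{obs:cut} it meets $F$ in at most one path. Contracting this path, if present, to $a$ gives a cycle of $M$ which is not longer.
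\end{proof}

\subsection{Frames of large girth}
\label{subsect:girth}

We choose the chords of our necklaces greedily, by a standard argument in the spirit of Erd\H{o}s and Sachs~\cite{ES63}.

\begin{lemma}\label{lem:greedy}
Let $d \ge 1$ and $g \ge 3$. Let $G$ be a graph of girth at least $g$ and maximum degree at most $\Delta$, and let $U \subseteq V(G)$. For each $v \in U$ let $W_v \subseteq V(G)$ satisfy
$$|W_v| \ge \frac{|U|}{20} + (\Delta + 21d)^g.$$
Then we can add to $G$, for every $v \in U$, exactly $d$ new edges from $v$ to $W_v$, so that the resulting graph has girth at least $g$.
\end{lemma}

\begin{proof}
We add the edges one at a time. When an edge $vw$ is added for $v$, we charge it to $w$. No vertex will be charged more than $20d$ times, so all degrees remain at most $D = \Delta + 21d$.

Suppose that $v$ still needs an edge. Fewer than $d|U|$ edges have been added, so fewer than $|U|/20$ vertices have been charged $20d$ times. At most $1 + D + \cdots + D^{g-1} < D^g$ vertices lie at distance less than $g$ from $v$. Hence some $w \in W_v$ belongs to neither of these two sets. We add the edge $vw$. Every cycle through it has length greater than $g$.
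\end{proof}

The next notion serves only to control the chromatic number. A \emph{signing} of a frame assigns a sign $+1$ or $-1$ to every vertex which is not a slot, so that adjacent signed vertices have opposite signs and the two neighbours of each slot have opposite signs.

\begin{lemma}\label{lem:frame}
For all $d,g \ge 3$ there is a frame $F$ with at least two slots such that
\begin{enumerate}
\item $F$ has girth at least $g$,
\item every vertex of $F$ which is not a slot has full degree at least $d$, and
\item $F$ has a signing in which its ends have opposite signs.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_0$ consist of a single vertex $u$. We construct frames $F_1, F_2, \ldots$ of girth at least $g$ with the following properties, which $F_0$ also has. In $F_j$, the vertex $u$ is not a slot and has full degree $j+2$, while all other vertices which are not slots have full degree at least $d$. Moreover, $F_j$ has a signing in which $u$ and the last vertex have sign $+1$ and the first vertex has sign $(-1)^j$.

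Suppose that $F_j$ is given. Take the necklace without chords for a large odd $r$. It has maximum degree~3 and girth $10r+1$. Give $m_i$ the sign $(-1)^i$, give $t$ the sign $+1$, and give $s$ the sign $(-1)^{j+1}$. Let $U$ consist of $s$, $t$, and all beads, so that $|U| = 5r+2$. For $v \in U$, let $W_v$ be the set of beads which may be joined to $v$ by a chord and whose sign is opposite to that of $v$.

The $r$ beads whose indices lie in a given residue class modulo~5 all have the same type, and their signs alternate. Hence $|W_v| \ge (r-1)/2$ for every $v \in U$. For sufficiently large $r$ we have $10r + 1 \ge g$ and
$$\frac{r-1}{2} \ge \frac{5r+2}{20} + (3+21d)^g.$$
Lemma~\ref{lem:greedy} now gives a necklace $M$ of girth at least $g$ in which every vertex of $U$ has degree at least $d$ and every chord joins vertices of opposite signs.

Put $F_{j+1} = M[F_j,u]$. By Lemma~\ref{lem:extension}, this is a frame of girth at least $g$. The full degree of $u$ has grown by one, and those of the other vertices of $F_j$ are unchanged. It remains to check the signs. The vertex $s$ and the first vertex of $F_j$ have opposite signs. Since $N = 5r$ is odd, $m_N$ has sign $-1$, while its neighbours $u$ and $t$ have sign $+1$. The neighbours of the slot $x_1$ are the last vertex of $F_j$ and $m_1$, with signs $+1$ and $-1$. For $i \ge 2$, the neighbours $m_{i-1}$ and $m_i$ of $x_i$ have opposite signs. Thus $F_{j+1}$ has all the required properties.

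Finally, let $F = F_j$ for an odd $j \ge d-2$.
\end{proof}

\section{Results}
\label{sect:results}

\subsection{Uniquely hamiltonian graphs}
\label{subsect:main}

If we fill the slots of a frame with copies of the same frame, and repeat this, then only the innermost slots have small degree. Each of them may be joined to one hub in every frame which encloses it. We must choose $d-2$ of these edges at every innermost slot without creating a short cycle. The following theorem provides such a choice.

A \emph{complete $m$-ary tree} is a rooted tree in which every internal node has $m$ children and all leaves have the same distance from the root.

\begin{theorem}[Alon, Kostochka, Reiniger, West, and Zhu~{\cite[Theorem~1.3]{AKRWZ16}}]\label{thm:trees}
For all positive integers $m$, $q$, and $g$ there is a graph $T^+$ of girth at least $g$ which is obtained from a complete $m$-ary tree $T$ by adding, for every leaf, edges joining this leaf to $q$ of its ancestors.
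\end{theorem}

The added edges are called \emph{augmenting edges}. In~\cite{AKRWZ16} these graphs are used to construct sparse graphs of large girth and large chromatic number. We bound the girth as is done there, by projecting cycles to $T^+$.

\begin{lemma}\label{lem:route}
For all $d,g \ge 3$ there is a route $Y$ of girth at least $g$ in which the smallest full degree is exactly $d$, and which has a proper $3$-colouring giving its ends different colours.
\end{lemma}

\begin{proof}
Let $F$ be the frame from Lemma~\ref{lem:frame}, and let $m$ be its number of slots. Take $T$ and $T^+$ from Theorem~\ref{thm:trees} with $q = d-2$. For every internal node $\nu$ of $T$, take a copy $F_\nu$ of $F$ and fix a bijection $\mu \mapsto x_\mu$ from the children of $\nu$ to the slots of $F_\nu$.

We define a route $X_\nu$ for every node $\nu$, working from the leaves to the root. If $\nu$ is a leaf, then $X_\nu$ consists of the single vertex $\nu$. If $\nu$ is internal, then $X_\nu$ is the following filling of $F_\nu$. For each child $\mu$ of $\nu$, replace the slot $x_\mu$ with $X_\mu$, and join the hub of $x_\mu$ to every leaf $\lambda$ of $T$ which lies in $X_\mu$ and for which $\lambda\nu$ is an augmenting edge. Since $F_\nu$ is a frame, $X_\nu$ is a route with the same ends as $F_\nu$. Let $Y$ be the route obtained at the root.

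The vertices of $Y$ are the leaves of $T$ and those vertices of the frames $F_\nu$ which are not slots. Every edge of $Y$ is an edge between two such vertices of the same frame, a link edge, or a hub edge.

\smallskip

\noindent \emph{Degrees.} The full degree in $Y$ of a vertex of $F_\nu$ is at least its full degree in $F_\nu$, and hence at least $d$. A leaf of $T$ is incident with two link edges and $d-2$ hub edges and is not an end of $Y$, so its full degree is exactly $d$.

\smallskip

\noindent \emph{Girth.} Define $\pi \colon V(Y) \to V(T)$ by sending the vertices of $F_\nu$ to $\nu$ and each leaf to itself. Then $\pi$ sends an edge within a frame to a single node and a link edge to an edge of $T$. It sends the hub edges bijectively to the augmenting edges. Let $C$ be a cycle of $Y$.

Suppose first that $C$ contains a hub edge $e$. The image of the path $C - e$ is a walk in $T^+$ of length at most $|E(C)|-1$ which joins the ends of $\pi(e)$ and does not use $\pi(e)$. So $T^+$ contains a cycle of length at most $|E(C)|$, and therefore $|E(C)| \ge g$.

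Suppose now that $C$ contains no hub edge. Let $\nu$ be the node farthest from the root such that $X_\nu$ contains $C$. This node is internal. For each child $\mu$ of $\nu$, the only edges by which $C$ can enter or leave $X_\mu$ are two link edges. By Observation~\ref{obs:cut}, the cycle $C$ meets $X_\mu$ in at most one path. Contracting each such path to the slot $x_\mu$ gives a cycle of $F_\nu$. Again $|E(C)| \ge g$.

\smallskip

\noindent \emph{Colouring.} We equip each $F_\nu$ with the signing from Lemma~\ref{lem:frame} or with its negative, working from the root to the leaves. At the root the choice is arbitrary. Let $\mu$ be an internal child of a node whose frame is already signed. Choose the signing of $F_\mu$ in which its first vertex and the predecessor of $x_\mu$ have opposite signs. The ends of $F_\mu$ have opposite signs, and so do the two neighbours of $x_\mu$. Hence the last vertex of $F_\mu$ and the successor of $x_\mu$ also have opposite signs.

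Every hub edge is incident with a leaf of $T$. So the two signs properly colour the graph obtained from $Y$ by deleting the leaves of $T$, and the ends of $Y$ receive different colours. The leaves of $T$ are pairwise non-adjacent in $Y$, and we give them a third colour.
\end{proof}

\begin{theorem}\label{thm:main}
For all $d,g \ge 3$ there is a $3$-colourable uniquely hamiltonian graph of minimum degree $d$ and girth at least $g$.
\end{theorem}

\begin{proof}
Arrange $g$ copies of the route $Y$ from Lemma~\ref{lem:route} in a cyclic order, and join the last vertex of each copy to the first vertex of the next. The resulting graph has minimum degree $d$. Using the same colouring in every copy shows that it is 3-colourable. Exactly two edges leave each copy, so a cycle which is not contained in one copy passes through all $g$ copies. Thus the girth is at least $g$. By Observation~\ref{obs:cut}, a hamiltonian cycle meets each copy in a hamiltonian path between its ends. There is exactly one such path in each copy, and together they form a hamiltonian cycle.
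\end{proof}

Following~\cite{GMZ20}, we call a graph with exactly one hamiltonian path \emph{uniquely traceable}. As observed there, such a graph on at least two vertices has exactly two vertices of degree~1. Attaching a pendant edge to each end of $Y$ gives the following.

\begin{observation}
For all $d,g \ge 3$ there is a uniquely traceable graph of girth at least $g$ in which all but two vertices have degree at least $d$.
\end{observation}

\subsection{Graphs with exactly $k$ hamiltonian cycles}
\label{subsect:k}

We first prescribe the number of hamiltonian paths and the girth, without regard to the degrees.

\begin{lemma}\label{lem:kpaths}
For all $k \ge 0$ and $g \ge 3$ there is a $3$-colourable graph $R$ of girth at least $g$ with two vertices $s$ and $t$ such that $R$ has exactly $k$ hamiltonian $st$-paths.
\end{lemma}

\begin{proof}
For $k = 0$, take $K_{1,3}$ and two of its leaves. Let $k \ge 1$.

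We define graphs $L_j$ with vertices $p$, $a_j$, and $b_j$. The graph $L_0$ has the single vertex $p = a_0 = b_0$. To obtain $L_{j+1}$ from $L_j$, add two vertices $a_{j+1}$ and $b_{j+1}$, the edges $b_ja_{j+1}$ and $a_{j+1}b_{j+1}$, and a path of length $g$ from $b_{j+1}$ to $a_j$ whose inner vertices are new. Every cycle which meets a new vertex contains all new vertices, so all $L_j$ have girth at least $g$. A path from $p$ to a new vertex must first reach $a_j$ or $b_j$ within $L_j$. By induction, $a_j$ and $b_j$ have distance at least $j$ from $p$ in $L_j$.

We claim that $L_j$ has exactly one hamiltonian $a_jb_j$-path and exactly one hamiltonian $pa_j$-path. This is clear for $j = 0$. All new vertices of $L_{j+1}$ have degree~2. Hence the hamiltonian $a_{j+1}b_{j+1}$-paths of $L_{j+1}$ consist of all new edges except $a_{j+1}b_{j+1}$, together with a hamiltonian $a_jb_j$-path of $L_j$. Similarly, the hamiltonian $pa_{j+1}$-paths consist of all new edges except $b_ja_{j+1}$, together with a hamiltonian $pa_j$-path of $L_j$. The claim follows by induction.

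Let $B$ be a cycle of length $k(g+2)$ with edges $v_1w_1, \ldots, v_kw_k$ in this order, where $g$ further vertices lie between $w_i$ and $v_{i+1}$, indices taken modulo $k$. Add a vertex $s$ adjacent to all $v_i$ and a vertex $t$ adjacent to all $w_i$. The resulting graph $B'$ has exactly $k$ hamiltonian $st$-paths, the $i$-th of which consists of $sv_i$, the path $B - v_iw_i$, and $w_it$.

We obtain $R$ from $B'$ by replacing each $v_i$ and each $w_i$ with a copy of $L_g$. The edge to $s$ or $t$ is attached at $p$, the edge $v_iw_i$ is attached at $b_g$, and the remaining edge of $B$ is attached at $a_g$. By Observation~\ref{obs:cut}, every hamiltonian $st$-path of $R$ contracts to a hamiltonian $st$-path of $B'$. To expand the $i$-th path of $B'$, we must traverse the copies at $v_i$ and $w_i$ between $p$ and $a_g$, and all other copies between $a_g$ and $b_g$. By the claim, this can be done in exactly one way.

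A cycle of $R$ through $s$ or $t$ traverses some copy of $L_g$ from $p$ to $a_g$ or $b_g$. Every other cycle lies in a copy of $L_g$ or contracts to $B$. So $R$ has girth at least $g$. Finally, delete from $R$ the unreplaced vertices of $B$ and the inner vertices of the paths of length $g$ used to build the copies of $L_g$. What remains is a union of $k$ internally disjoint $st$-paths of equal length, which is bipartite. The deleted vertices have degree~2, so a 2-colouring of this union extends to a 3-colouring of $R$.
\end{proof}

\begin{theorem}\label{thm:universal}
Let $k \ge 0$ and $d,g \ge 3$, and let $H$ be a non-empty graph of girth at least $g$. There are infinitely many graphs which have exactly $k$ hamiltonian cycles, minimum degree $d$, girth at least $g$, and chromatic number at most $\max\{3,\chi(H)\}$, and which contain $H$ as an induced subgraph.
\end{theorem}

\begin{proof}
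Take $Y$ from Lemma~\ref{lem:route} and $R$ from Lemma~\ref{lem:kpaths}, regarding $s$ as the first and $t$ as the last vertex of $R$. Let $\ell = |V(H)|$ and let $n > (\ell+1)g$ be large. Arrange $R$, copies $Y_0, \ldots, Y_n$ of $Y$, and single vertices $z_1, \ldots, z_n$ in the cyclic order
$$R,\ Y_0,\ z_1,\ Y_1,\ z_2,\ \ldots,\ z_n,\ Y_n.$$
Join the last vertex of each member of this ring to the first vertex of the next. Then add a copy of $H$ on the vertex set $\{z_g, z_{2g}, \ldots, z_{\ell g}\}$, and call the result $G_0$. A cycle of $G_0$ which does not lie in $R$, in $H$, or in some $Y_i$ follows the ring from one vertex of $H$ to the next. Hence $G_0$ has girth at least $g$. Its maximum degree does not depend on $n$.

We colour $G_0$ properly with the colours $1, \ldots, \max\{3,\chi(H)\}$. First colour $H$ and $R$. Then split the set $W$ of the $n-\ell$ vertices $z_i$ outside $H$ as evenly as possible between the colours 1 and~2. For each $Y_i$, at least two of the colours $1,2,3$ are available at each end. So we may choose different available colours for the two ends, and permute the colouring from Lemma~\ref{lem:route} accordingly.

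Let $U = V(R) \cup \{z_1, \ldots, z_n\}$. For $v \in U$, let $W_v$ consist of the vertices of $W$ whose colour differs from that of $v$. Then $|W_v| \ge (n-\ell-1)/2$ and $|U| = n + |V(R)|$, so Lemma~\ref{lem:greedy} applies for all sufficiently large $n$. Let $G$ be the resulting graph. It has girth at least $g$, and the colouring is still proper. The vertices of $U$ have degree at least $d$ and no edge has been added at any $Y_i$, so $G$ has minimum degree exactly $d$. Every new edge has an end in $W$, so $H$ is an induced subgraph of $G$.

Exactly two edges of $G$ leave each $Y_i$. A hamiltonian cycle therefore uses both, and traverses $Y_i$ along the unique hamiltonian path between its ends. This determines both edges of the cycle at every $z_i$. All edges of $H$ and all new edges are incident with some $z_i$, so none of them lies on a hamiltonian cycle. Hence the hamiltonian cycles of $G$ correspond bijectively to the $k$ hamiltonian $st$-paths of $R$. Different values of $n$ give graphs of different orders.
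\end{proof}

\begin{theorem}\label{thm:parameters}
For all integers $k \ge 0$ and $d,g,c \ge 3$ there are infinitely many graphs with exactly $k$ hamiltonian cycles, minimum degree $d$, girth $g$, and chromatic number $c$.
\end{theorem}

\begin{proof}
Erd\H{o}s~\cite{Er59} proved that there is a graph of girth at least $g$ and chromatic number at least $c$. After deleting vertices, we may assume that its chromatic number is exactly $c$. Apply Theorem~\ref{thm:universal} to the disjoint union of this graph and a cycle of length $g$.
\end{proof}

Theorem~\ref{thm:parameters} fails for $c = 2$, since every bipartite uniquely hamiltonian graph has a vertex of degree~2~\cite{Th96}.

\subsection{Remarks on order and regularity}
\label{subsect:remarks}

The graphs from Theorem~\ref{thm:main} are very large, because the trees in Theorem~\ref{thm:trees} are necessarily very tall~\cite{AKRWZ16}. If no condition is placed on the girth, the trees are not needed and the necklaces give much smaller graphs.

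\begin{observation}\label{obs:order}
For every $d \ge 3$ there is a uniquely hamiltonian graph of minimum degree at least $d$ and order at most $10^d (d!)^2$.
\end{observation}

\begin{proof}
Let $n_d$ be the smallest order of a route in which all full degrees are at least $d$, so that $n_2 = 1$. For $d \ge 3$, take the necklace with $r = d-1$ and all possible chords. In it, $s$, $t$, and all beads have degree at least $d$. Starting from a single vertex $u$, apply Lemma~\ref{lem:extension} with this vertex and a copy of this necklace $d-2$ times. We obtain a frame with at most $5d^2$ slots and at most $5d^2$ other vertices, the latter all of full degree at least $d$.

Fill every slot with a route of order $n_{d-1}$ whose full degrees are at least $d-1$, and join the hub to all vertices of that route. This shows that $n_d \le 10d^2 n_{d-1}$, whence $n_d \le 10^{d-2}(d!)^2/4$. Finally, join three copies of such a route in a ring as in the proof of Theorem~\ref{thm:main}.
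\end{proof}

These graphs have minimum degree at least $(\frac12 - o(1))\ln n/\ln\ln n$, where $n$ is their order. We have not been able to close the gap between this and the upper bound $O(\log n)$ of Bondy and Jackson.

The graphs from Theorem~\ref{thm:main} have connectivity~2, and we do not know whether a uniquely hamiltonian graph can have both large girth and large connectivity. Our construction also depends on hubs of very large degree. Some irregularity is unavoidable for $d \ge 17$ by~\cite{LLN26}, and our results leave Sheehan's conjecture open.

\end{document}
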